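# Erdős–Szekeres products grow faster than any power

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f(n)$ be the least possible maximum modulus on the unit circle of a product $\prod_{i=1}^n(1-z^{a_i})$ with positive integer exponents. We prove that $\log f(n)\ge(\log n)^{6/5-o(1)}$. This confirms the conjecture that $f(n)$ grows faster than every power of $n$. The best previous lower bound was $f(n)\ge2\sqrt n$.

## 1. Introduction

For positive integers $a_1,\dots,a_n$, not necessarily distinct, put
$$P(z)=\prod_{i=1}^n(1-z^{a_i}),\qquad f(n)=\inf_{a_1,\dots,a_n}\ \max_{|z|=1}|P(z)|.$$
In 1959 Erdős and Szekeres [ES] asked how fast $f(n)$ grows, and gave the bound $f(n)\ge\sqrt{2n}$. It has long been conjectured that $f(n)$ exceeds every power of $n$; see [Bo, Problem P3] and the history in [Ta]. To our knowledge, the only improvement of the general lower bound is Tang's $f(n)\ge2\sqrt n$ [Ta]. Stronger bounds are known under restrictions on the exponents, for example in the work of Bourgain and Chang [BC]. The best upper bound is $\log f(n)\ll(\log n)^4$, due to Belov and Konyagin [BK].

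We prove the conjecture in a stronger form. Write $e(x)=e^{2\pi ix}$.

**Theorem 1.** For every $\eta>0$, all $n\ge n_0(\eta)$ and all positive integers $a_1,\dots,a_n$,
$$\int_0^1\big|\log|P(e(x))|\big|\,dx\ge(\log n)^{6/5-\eta}.$$
Consequently $f(n)\ge\exp\big((\log n)^{6/5-o(1)}\big)$, and $f(n)/n^C\to\infty$ for every $C$.

The consequence holds because $\log|P|$ has mean zero on the circle. The sum of the absolute values of the coefficients of $P$ is therefore also superpolynomial. So these products cannot give Prouhet–Tarry–Escott solutions of polynomial size. We do not determine the exact order of $\log f(n)$.

**The method.** In their work on $N$-Koszul algebras, Chen and Liu [CL] take the norm of such a product at a primitive $p$-th root of unity $\zeta$. If the prime $p$ divides no exponent, then $\prod_{j=1}^{p-1}P(\zeta^j)=p^n$. This ties the values at roots of unity to the zero at $1$, and they play it against integrality. Their identity is the limit as $z\to1$ of
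$$\prod_{\zeta^q=1}P(\zeta z)=P(z^q)\qquad(q\text{ coprime to all }a_i).$$
We use the same principle for many $q$ at once, with archimedean estimates in place of their $p$-adic ones. We show that a peak of $\log|P|$ reappears, with $1/q$ of its height, at most of its $q$-th roots, and that these copies can be made disjoint.

This is applied twice. Suppose the theorem fails. Using $q$ up to $\exp((\log n)^{1-o(1)})$, we show that the highest peaks have little mass (Section 5). Integrality of the multiplicities then confines the peaks to neighbourhoods of a few finite subgroups (Section 6). That makes much smaller $q$ usable, and these show that the highest peaks have large mass (Section 7).

## 2. Preliminaries

Throughout, $n$ is large and
$$L=\log n,\qquad\kappa=1/\log L,\qquad B=L^4,\qquad N=\lfloor\exp(L/(\log L)^7)\rfloor.$$
Integrals are over $\mathbb T=\mathbb R/\mathbb Z$, and $\|x\|$ is the distance to the nearest integer. We write $|E|$ for measure or cardinality, and $\mu,\tau,\omega$ for the usual arithmetic functions. For finitely supported $g$ on $\mathbb Z$ let $\hat g(x)=\sum_a g(a)e(ax)$. Then $\|\widehat{gh}\|_1\le\|\hat g\|_1\|\hat h\|_1$.

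We use the following results on finite nonempty sets of integers. The first three are in [TV].

* **Rudin.** If $\Lambda$ is dissociated (has distinct subset sums) and $p\ge2$, then $\|\hat1_\Lambda\|_p\ll\sqrt{p|\Lambda|}$.
* **Plünnecke and Ruzsa.** If $|K+K|\le Z|K|$, then $|iK-jK|\le Z^{i+j}|K|$. Also $|V||U-U'|\le|V-U||V-U'|$ (the triangle inequality).
* **Balog–Szemerédi–Gowers.** If $\int|\hat1_U|^4\ge|U|^3/M$ with $M\ge2$, then some $U'\subset U$ has $|U'|\ge M^{-O(1)}|U|$ and $|U'+U'|\le M^{O(1)}|U'|$.
* **Sanders** [Sa, Theorem 1.1]. If $|K+K|\le Z|K|$ with $Z\ge2$, then $2K-2K$ contains a proper progression $\{\sum_{i\le d}l_ix_i:|l_i|\le N_i\}$ with $d\ll\log^6Z$ and size at least $\exp(-O(\log^7Z))|K|$.

Let $w(a)=\#\{i:a_i=|a|\}$, let $A=-A$ be its support, and put
$$G=\hat w,\qquad F(x)=-2\log|P(e(x))|=\sum_{k\ge1}\frac{G(kx)}k .$$
The series converges in $L^2$, and $\|F\|_2\le2n$. The Fourier coefficients of $F$ are $c(0)=0$ and $c(a)=\sum_{k\mid a}w(a/k)/k$. Thus $0\le w\le c\le\|F\|_1$.

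Rudin's inequality and Möbius inversion, both used below, were applied to $F$ in [BC].

**Lemma 2.** If $\|F\|_1\le L^2$, the exponents can be replaced by positive integers at most $e^{L^7}$ while changing $\|F\|_1$ by $O(1)$.

*Proof.* Let $\lambda=(\lambda_1,\dots,\lambda_d)$ list a maximal dissociated set of exponents. By the inequalities of Hölder and Rudin,
$$d\le\sum_i c(\lambda_i)\ll\|F\|_1^{1-2/L}\|F\|_2^{2/L}\sqrt{Ld},$$
so $d\ll L^5$. By maximality, $a_i=v_i\cdot\lambda$ with $v_i\in\{0,\pm1\}^d$.

Let $\mathcal R=\mathbb Z^d\cap[-n^4,n^4]^d$. Let $V$ be the orthogonal complement of $\{r\in\mathcal R:r\cdot\lambda=0\}$. By Cramer's rule, $V$ has an integer basis with entries of size $n^{O(d)}$. Every other $r\in\mathcal R$ is a nonzero linear form on $V$, since $\lambda\in V$. The product of these forms is nonzero at some combination $\lambda'$ of the basis with coefficients in $\{0,\dots,|\mathcal R|\}$. Then $\lambda'$ and $\lambda$ satisfy the same relations from $\mathcal R$. The numbers $a_i'=|v_i\cdot\lambda'|$ satisfy $1\le a'_i\le n^{O(d)}\le e^{L^7}$.

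For either set of exponents, $\sum_{k\le n^2}G(kx)/k$ is bounded by $n^2$ and is within $O(1)$ of $F$ in $L^2$. Its moments of order at most $n^2$ are the same for both sets. Finally, by Jackson's theorem, $|u|$ is within $O(1)$ of a polynomial of degree $n^2$ on $[-n^2,n^2]$. ∎

It therefore suffices to fix $0<\eta<1/5$ and derive a contradiction from the following assumption, **which is in force from now on**:
$$a_i\le e^{L^7}\ \text{ for all } i,\qquad\|F\|_1\le L^{6/5-\eta}.\tag{1}$$
In particular $w\le c\le L^2$ and $n/L^2\le|A|\le2n$.

An integer $1\le m\le e^{L^8}$ has at most $2L^8$ prime factors. Splitting the Euler product at $L^9$, below which $p^\kappa\le e^9$, gives
$$\sum_{k\mid m}k^{\kappa-1}\le(\log L)^{O(1)}.\tag{2}$$

Next, if $|b_l|\le\tau(l)$ and $1/2\le Y\le n$, then
$$\Big\|\sum_{l>Y}\frac{b_l}{l}G(l\,\cdot)\Big\|_2^2\le L^6nY^{-\kappa}.\tag{3}$$
Indeed, the part with $l>n^3$ has norm at most $2n(\sum_{l>n^3}\tau(l)^2/l^2)^{1/2}\le1$. In the remaining part, the $m$-th Fourier coefficient has size at most $L^2Y^{-\kappa}(\sum_{k\mid m}k^{\kappa-1})^2\le L^3Y^{-\kappa}$. The absolute values of these coefficients sum to $O(nL^2)$, and (3) follows. In particular $\|F\|_2^2\le2L^6n$.

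For $Y\ge1$, Möbius inversion gives
$$G(x)=\sum_{k\le Y}\frac{\mu(k)}kF(kx)+\sum_{l>Y}\frac{b_l}lG(lx),\qquad|b_l|\le\tau(l).\tag{4}$$
Taking $Y=n^3$ shows that $\|G\|_1\le B$.

Finally, let $\beta_t$ be the distribution of $(v-v')t$, where $v,v'$ are independent and uniform in $\{0,\dots,N-1\}$. Then $\hat\beta_t(x)=\mathcal F(tx)$, where
$$\mathcal F(\xi)=\Big|\frac1N\sum_{v=0}^{N-1}e(v\xi)\Big|^2\le\min\big(1,(2N\|\xi\|)^{-2}\big).$$
Also $\mathcal F(\xi)\gg1$ for $\|\xi\|\le1/(2N)$.

## 3. Decomposing the exponents

**Proposition 3.** Let $L^{1/10}\le\ell\le L^{1/2}$. There are $J\le4B$, positive integers $t_1,\dots,t_J\le4e^{L^7}$, a number $R$ with $e^\ell\le R\le\exp(\ell L^{o(1)})$, and a decomposition $w=w_0+\dots+w_J$ into functions supported in $A$, such that:

(a) $\sum_a|w_0(a)|\le ne^{-\ell}$.

(b) For $j\ge1$, we have $\sum_i|\hat w_j(x_i)|\le Rn$ whenever the points $t_jx_i$ are pairwise at distance at least $1/N$.

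(c) The set $\{|G|\ge2ne^{-\ell}\}$ is covered by at most $R$ sets of the form $\{x:\|t_jx-\gamma\|\le1/(2N)\}$.

*Proof.* Put $D=e^{2\ell}$, which exceeds every fixed power of $L$. For nonempty $U\subset A$ let $W(U)=\{|\hat1_U|\ge|U|/(2B)\}$. Since $|U|\le\sum_Uw\le\int|G||\hat1_U|$, we have
$$\int_{W(U)}|G|\ge\tfrac12.\tag{5}$$

*Step 1: a greedy partition.* Let $Z=L^{C_0}$, with $C_0$ a large absolute constant. Call a set *structured* if it lies in a translate of some $K\subset A$ with $|K+K|\le Z|K|$. This class contains singletons and is closed under subsets, translation and negation. Partition $A$ into pieces $A_1,A_2,\dots$, each a largest structured subset of what remains. The sizes $g_s=|A_s|$ are nonincreasing.

Choose $d$ maximizing $d^2g_d$, and put $U=\bigcup_{s\ge d/2}A_s$. Then $|U|\ge dg_d/2$. Every structured subset of $U$ has size at most $g_{\lceil d/2\rceil}\le4g_d$. In particular $1_U*1_{A_s}\le4g_d$, so
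$$\|1_U*(w1_{A_s})\|_{\ell^2}^2\le4L^4g_d|U|g_s\le16L^4|U|^3/s^2.$$
Also $\|1_U*(w1_U)\|_{\ell^2}^2\le L^4|U|^3$. Summing norms over $s<d/2$ gives $\|1_U*w\|_{\ell^2}\ll L^3|U|^{3/2}$. By Parseval, $\int_{W(U)}|G|^2\ll B^2L^6|U|$.

Now (5) and Cauchy–Schwarz give $|W(U)|\ge L^{-O(1)}/|U|$. Hence $\int|\hat1_U|^4\ge L^{-O(1)}|U|^3$, with exponent independent of $C_0$. For $C_0$ large, Balog–Szemerédi–Gowers gives a structured subset of $U$ of size at least $|U|/Z$. Thus $4g_d\ge dg_d/(2Z)$, so $d\le8Z$. It follows that
$$g_s\le128Z^2n/s^2\qquad\text{for all }s.$$
Call $A_s$ *large* if $g_s\ge n/D^2$. There are at most $2D^2$ large pieces, and the other pieces contain $O(Zn/D)$ points in total.

*Step 2: few directions.* Call two large pieces *close* if $|A_s\cap(m+A_{s'})|\ge n/D^5$ for some $m$. If they are not close, then $\int|\hat1_{A_s}\hat1_{A_{s'}}|^2\le g_sg_{s'}n/D^5$. Since $|G|\le2n$, this gives
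$$\int_{W(A_s)\cap W(A_{s'})}|G|\le32B^4/D.$$
By (5) and inclusion–exclusion, $\lceil4B\rceil$ pairwise non-close pieces would force $\|G\|_1\ge2B-o(1)$. So a maximal pairwise non-close family has $J\le4B$ members.

Let $K_j$ witness that the $j$-th member is structured, and put $H_j=2K_j-2K_j$. This set is symmetric and contains $0$, and
$$n/D^2\le|H_j|\le|5H_j|\le Dn.$$
The longest side of Sanders's progression gives $1\le t_j\le4e^{L^7}$ with $vt_j\in H_j$ for all $|v|\le N$.

Let $C_j$ be the union of the large pieces close to the $j$-th member. The sets $C_1,\dots,C_J$ cover all large pieces. Each piece $A_s\subset C_j$ has a subset $V$ of size at least $n/D^5$ lying in a translate of $H_j$. Hence $|A_s+H_j|\le|V-A_s||V-H_j|/|V|\le D^7n$, and so $|C_j+H_j|\le D^{10}n$.

*Step 3: clustering.* We use ball growing, as in the construction of sparse covers [AP]. The function
$$\rho(i,j)=\log_D\frac{|H_i+H_j|}{\sqrt{|H_i||H_j|}}$$
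is symmetric, satisfies the triangle inequality, and has $\rho(j,j)\le1$. Put $k_0=\lceil\sqrt{\log L}\rceil$. We remove the indices $1,\dots,J$ in rounds.

Let $I$ be the set of remaining indices, and let $I(j,r)=\{i\in I:\rho(i,j)\le r\}$. Each $j\in I$ has a radius $r=40\cdot3^k$, with $0\le k<k_0$, such that $|I(j,3r)|\le J^{1/k_0}|I(j,r)|$. Some one radius $r$ works for at least $|I|/k_0$ indices. Among these choose a maximal set of *centres* at pairwise distances greater than $3r$. Their balls $I(j,r)$ are disjoint and contain at least $|I|/(k_0J^{1/k_0})$ indices in total. Remove these balls, completing the round. The process ends after $\nu_0\le L^{o(1)}$ rounds, and every radius is at most $L^{o(1)}$.

For a centre $j$, put $U_j=\bigcup_{i\in I(j,r)}C_i$. For $i\in I(j,r)$,
$$|C_i+4H_j|\le\frac{|C_i+H_i|\,|H_i+H_j|\,|5H_j|}{|H_i||H_j|}\le D^{r+16}n.$$
So $|U_j+4H_j|\le D^{r+17}n$. Define $\phi_j=1_{U_j+H_j}*1_{H_j}/|H_j|$. This function takes values in $[0,1]$, equals $1$ on $U_j$, and is supported in $U_j+2H_j$. By Cauchy–Schwarz, $\|\hat\phi_j\|_1\le D^r$.

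Let $j\ne j'$ be centres of the same round. The overlap $V=(U_j+2H_j)\cap(U_{j'}+2H_{j'})$ satisfies
$$|V|\le\frac{|V+H_j||V+H_{j'}|}{|H_j+H_{j'}|}\le D^{36-r}n\le n/D^4.$$

*Step 4: the decomposition.* Let $\Phi_\nu$ be the sum of the $\phi_j$ over the centres of round $\nu$. Define
$$w_0=w\prod_\nu(1-\Phi_\nu),\qquad w_j=w\phi_j\prod_{\nu'<\nu}(1-\Phi_{\nu'})\quad(j\text{ a centre of round }\nu),$$
and put $w_j=0$ for the other indices. These functions sum to $w$.

Outside the overlaps, $|w_0|\le w$ and $w_0$ vanishes on the large pieces. The overlaps contain at most $J^2n/D^4$ points, and on them $|w_0|\le L^2J^{\nu_0}\le D$. So $\sum|w_0|\le L^{O(1)}n/D$, which proves (a).

For a centre $j$, submultiplicativity gives $\|\hat w_j\|_1\le\exp(\ell L^{o(1)})$. The function $\chi=1_{U_j+3H_j}*\beta_{t_j}$ equals $1$ on the support of $w_j$, so $\hat w_j=\hat w_j*\hat\chi$. Moreover $|\hat\chi(x)|\le D^{r+17}n\,\mathcal F(t_jx)$. The sum of $\mathcal F$ over any $1/N$-separated set is $O(1)$, and (b) follows.

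If $|G(x)|\ge2ne^{-\ell}$, then $|\hat w_j(x)|\ge ne^{-\ell}/J$ for some $j\ge1$. For each $j$, a maximal $1/N$-separated set of the corresponding points $t_jx$ has at most $JRe^\ell$ elements, by (b). This gives a cover by $2J^2Re^\ell$ sets of the required form. Enlarging $R$ proves (c). ∎

## 4. Transporting peaks to their $q$-th roots

Suppose we are given:

* numbers $L^{20}\le p_0\le X$ such that $Y=X^{10/\kappa}\le\sqrt n$;
* a set $\mathcal T$ of at most $4B$ positive integers, each at most $e^{L^8}$;
* a measurable set $E\subset\mathbb T$ with $|E|\le X/n$.

Let $\mathcal Q$ consist of the squarefree $q\le X$ with $\omega(q)\le10\log L$ whose prime factors exceed $p_0$ and divide no member of $\mathcal T$. This set contains $1$ and is closed under taking divisors. We have
$$\sum_{q\in\mathcal Q}\frac1q\gg\frac{\log X}{\log p_0}.\tag{6}$$
Indeed, only $O(L^{12})$ primes divide a member of $\mathcal T$. So $\prod(1-1/p)^{-1}\ll\log p_0$ over all excluded primes, by Mertens's theorem. Restricting to squarefree numbers costs at most a factor $\zeta(2)$. The condition on $\omega(q)$ removes at most $2^{-10\log L}\sum_{q\le X}\tau(q)/q=o(1)$.

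For a prime $p\in\mathcal Q$, call $z\in\mathbb T$ *$p$-bad* if $\|htz\|\le Y^{-3}$ for some $t\in\mathcal T$ and some integer $h$ with $|h|\le Y^2$ and $p\nmid h$. For $q\in\mathcal Q$, call $x$ *$q$-primitive* if there is no prime $p\mid q$ for which $(q/p)x$ is $p$-bad. The definition gives
$$x\text{ is }q\text{-primitive},\quad t\in\mathcal T,\quad|h|\le Y^2,\quad\|htx\|\le Y^{-4}\quad\Longrightarrow\quad q\mid h.\tag{7}$$

For each $y$, at most $|\mathcal T|$ solutions of $pz=y$ are $p$-bad. To see this, let two solutions $z,z'$ be bad with the same $t$ and with multipliers $h,h'$. Then $\|hh't(z-z')\|\le2/Y<1/p$ and $p\nmid hh't$, so $z=z'$.

By the Chinese remainder theorem, if $x$ is a uniform solution of $qx=y$, then the points $(q/p)x$ for $p\mid q$ are independent uniform solutions of $pz=y$. So the proportion of $q$-primitive solutions is at least $1-40B\log L/p_0\ge1/2$.

Given measurable sets $E_q\subset E$, define
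$$\Theta_q(x)=(1_{E_q}\operatorname{sgn}F)(qx)\cdot1[x\text{ is }q\text{-primitive}],\qquad\Theta=\sum_{q\in\mathcal Q}\Theta_q,$$
$$\mathcal E(g)=\sum_{q\in\mathcal Q}\ \sum_{l\le Y,\ q\nmid l}\frac1l\int\hat g(lx)\Theta_q(x)\,dx.$$

**Lemma 4.** We have
$$\int F\Theta\ge\sum_{q\in\mathcal Q}\frac1{2q}\int_{E_q}|F|-|\mathcal E(w)|-1.\tag{8}$$
For every $g$ supported in $A$,
$$|\mathcal E(g)|\le e^{O((\log L)^2)}\,|E|\sum_a|g(a)|.\tag{9}$$

*Proof.* We use the norm identity in the form
$$F(x)=\frac{F(qx)}q+\sum_{q\nmid l}\frac{G(lx)}l.$$
Integrate this against $\Theta_q$. The first term gives at least $\frac1{2q}\int_{E_q}|F|$. By (3), the terms with $l>Y$ contribute at most $(L^6nY^{-\kappa}|E|)^{1/2}\le1/X$ in absolute value. Summing over $q$ gives (8).

For (9), expand the primitivity condition by inclusion–exclusion:
$$\Theta_q(x)=\sum_{r\mid q}\mu(r)\,\theta_{q,r}\big((q/r)x\big),$$
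$$\theta_{q,r}(z)=(1_{E_q}\operatorname{sgn}F)(rz)\prod_{p\mid r}1[(r/p)z\text{ is }p\text{-bad}].$$
The count above gives $\|\theta_{q,r}\|_1\le|E|(4B)^{\omega(r)}/r$. The $r$-th term has frequency $m$ only if $q/r$ divides $m$, and then $1/r\le(q,m)/q$. Therefore
$$\Big|\int e(mx)\Theta_q(x)\,dx\Big|\le e^{O((\log L)^2)}|E|\,\frac{(q,m)}q.$$
Apply this with $m=la$, where $a\in A$, and use $(q,la)\le(q,l)(q,a)$. We have $\sum_{l\le Y}(q,l)/l\le2^{\omega(q)}L$. By (1), we also have
$$\sum_{q\in\mathcal Q}\frac{(q,a)}q\le L\cdot\#\{r\in\mathcal Q:r\mid a\}\le L\,(L^8)^{10\log L}.$$
These bounds give (9). ∎

## 5. The highest peaks have little mass

Put
$$S(\ell)=\int_{|F|>ne^{-\ell}}|F|.$$

**Proposition 5.** Uniformly for $L^{1/10}\le\ell\le L^{1/3}$, we have $S(\ell)\le\ell L^{1/5-\eta+o(1)}$.

*Proof.* Let $Y_1=e^{4\ell/\kappa}$ and $F_1(y)=\sum_{k\le Y_1}G(ky)/k$. Put
$$E=\{|F|>ne^{-\ell}\}\cap\{|F-F_1|\le ne^{-\ell}/2\}.$$
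Then $|E|\le L^2e^\ell/n$. By (3),
$$S(\ell)-\int_E|F|\le\frac{2e^\ell}n\|F\|_2\|F-F_1\|_2\le1.$$

Apply Proposition 3 with $2\ell$ in place of $\ell$. Let $\mathcal T=\{t_1,\dots,t_J\}$, and let $\Gamma$ be the set of at most $R$ pairs $(t_j,\gamma)$ in (c). If $y\in E$, then $|G(ky)|\ge ne^{-\ell}/(2L)\ge2ne^{-2\ell}$ for some $k\le Y_1$. Hence
$$\|kty-\gamma\|\le1/(2N)\quad\text{for some }k\le Y_1\text{ and }(t,\gamma)\in\Gamma.\tag{10}$$
Use Section 4 with $X=\exp(L/(\log L)^{10})$ and $p_0=(RY_1)^3$. Then $\log p_0\le\ell L^{o(1)}$ and $X/N\le Y^{-4}$.

*Disjointness.* Call $q\in\mathcal Q$ *exceptional for $y$* if there are a $q$-primitive $x$ with $qx=y$, a positive integer $l\le Y$ with $q\nmid l$, and a pair $(t,\gamma)\in\Gamma$ with $\|ltx-\gamma\|\le1/(2N)$.

Fix $y$ and $(t,\gamma)$, and suppose $(q,x,l)$ is one such witness. Choose a prime $p\mid q$ with $p\nmid l$. Any witness $(q',x',l')$ for the same $y,t,\gamma$ satisfies
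$$\|(l'q-lq')tx\|=\|q'(l'tx'-ltx)\|\le X/N.$$
By (7), $q\mid lq'$, and so $p\mid q'$. Thus, for each $y$, every exceptional $q$ is divisible by one of at most $R$ primes exceeding $p_0$. The reciprocals of the exceptional $q$ therefore sum to at most $RL/p_0\le1/2$.

Let $E_q$ be the set of $y\in E$ for which $q$ is not exceptional. Since $1\in\mathcal Q$, (6) gives
$$\sum_{q\in\mathcal Q}\frac1{2q}\int_{E_q}|F|\ge\frac14\sum_{q\in\mathcal Q}\frac1q\int_E|F|\ge\frac{L^{1-o(1)}}\ell\int_E|F|.\tag{11}$$

Suppose $\Theta_q(x)\Theta_{q'}(x)\ne0$ with $q'<q$. Apply (10) to $q'x$ and put $l=kq'\le Y$. Since $k<p_0$, we have $(k,q)=1$, so $q\nmid l$. Then $q$ is exceptional for $qx$, a contradiction. Hence $|\Theta|\le1$.

*The error term.* By (9) and Proposition 3(a), $|\mathcal E(w_0)|\le e^{O((\log L)^2)-\ell}=o(1)$.

Now let $j\ge1$. In each term of $\mathcal E(w_j)$ write $g=(q,l)$, $q=gr$ and $l=gk$. Then $(k,r)=1$ and $r>p_0$. If $x$ is $q$-primitive, then $z=gx$ is $r$-primitive. Changing variables gives
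$$|\mathcal E(w_j)|\le\sum_{g\le X}\sum_{k\le Y}\frac1{gk\,p_0}\int_E\ \sum_{(r,z)}|\hat w_j(kz)|\,dy.$$
The inner sum is over $r\in\mathcal Q$ coprime to $k$ and $r$-primitive $z$ with $rz=y$.

For fixed $k$ and $y$, the points $t_jkz$ in this sum are $1/N$-separated. Indeed, suppose $(r,z)$ and $(r',z')$ satisfy $\|t_jk(z-z')\|<1/N$. Multiplying by $r'$ gives $\|k(r'-r)t_jz\|\le X/N$. By (7), $r\mid r'$, and by symmetry $r=r'$. Now $z-z'$ is a multiple of $1/r$, with $r<N$ and $(t_jk,r)=1$. So $z=z'$.

Proposition 3(b) therefore gives $\sum_{j\ge1}|\mathcal E(w_j)|\le JL^2|E|Rn/p_0=o(1)$. By (8) and (11),
$$\frac{L^{1-o(1)}}\ell\,(S(\ell)-1)\le\|F\|_1+2.$$
The proposition follows from (1). ∎

## 6. Integrality locates the peaks

For a set $\mathcal T$ of integers, put
$$\mathfrak M(\delta)=\{x:\|tx\|\le\delta\text{ for some }t\in\mathcal T\}.$$
Also put $Y_0=L^{6/\kappa}$, so that $\log Y_0=6(\log L)^2$. The next proof combines random sampling of frequencies, as in [CLS], with rounding to integers, as in [GS].

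**Proposition 6.** Suppose $\log(1/\delta)=L^{1/5+o(1)}$. There is a set $\mathcal T$ of at most $4B$ positive integers, each at most $e^{L^8}$, such that
$$\int_{\mathbb T\setminus\mathfrak M(\delta)}|G|^2\le\delta n.$$

*Proof.* Apply Proposition 3 with $e^{-\ell}=\delta^2$. Then $R\ge\delta^{-2}$ and $\log R=L^{1/5+o(1)}$. For each $t=t_j$ we shall find a positive integer $Q=Q_j\le\sqrt N$ such that
$$\int|G(x)|^2\,|1-e(Qtx)|^2\,\mathcal F(tx-\gamma)\,dx\le n/R^5\qquad\text{for all }\gamma.\tag{12}$$
This suffices, with $\mathcal T=\{Q_jt_j\}$. Outside the covering sets in (c), the integral of $|G|^2$ is at most $2\delta^2nB$. On those sets but outside $\mathfrak M(\delta)$, it is $O(R\delta^{-2}n/R^5)$ by (12). Both bounds are $o(\delta n)$.

Fix $t$ and put $\psi=w*\beta_t$. Then $0\le\psi\le L^2$ and $\sum\psi=2n$, and $\psi$ is supported in $[-e^{L^8},e^{L^8}]$.

Write $F=F^\sharp+F^\flat$, where $F^\sharp=F\cdot1[|F|>n/R^8]$. Put
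$$\Psi^\sharp(x)=\sum_{k\le Y_0}\frac{\mu(k)}kF^\sharp(kx),$$
and define $\Psi^\flat$ in the same way. Let $u^\sharp$ and $u^\flat$ be their Fourier coefficients. Since $w(a)=\sum_{k\mid a}\mu(k)c(a/k)/k$ and $c(0)=0$, estimate (2) gives $|w-u^\sharp-u^\flat|\le0.1$ on the support of $\psi$.

We have $\|\Psi^\flat\|_2^2\le L^3n/R^8$. So the set $\{|u^\flat|>0.1\}$ has $\psi$-weight $O(L^5n/R^8)$. By Proposition 5,
$$\sigma:=\|\Psi^\sharp\|_1\le(1+\log Y_0)\,S(8\log R)\le L^{2/5-\eta+o(1)}.$$

Choose $m=\lceil L^{1-\eta}\rceil$ independent points $x_i$ with density $|\Psi^\sharp|/\sigma$, and put
$$u(a)=\frac\sigma m\sum_{i=1}^m\operatorname{sgn}\Psi^\sharp(x_i)\,e(-ax_i).$$
(If $\sigma=0$, take any points.) The mean of $u(a)$ is $u^\sharp(a)$. Since $m\ge\sigma^2L^{1/5+\eta-o(1)}$, Hoeffding's inequality shows that $|u(a)-u^\sharp(a)|>0.1$ has probability at most $R^{-8}$. We can therefore fix the $x_i$ so that the set $\mathcal B=\{a:|w(a)-u(a)|>0.3\}$ satisfies
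$$\sum_{a\in\mathcal B}\psi(a)\le n/R^7.$$

Dirichlet's approximation theorem gives $1\le Q\le\lceil L\rceil^m\le\sqrt N$ with $\|Qtx_i\|\le1/L$ for all $i$. Then $|u(a)-u(a-Qt)|\le2\pi\sigma/L<0.4$ for all $a$. The function $h(a)=w(a)-w(a-Qt)$ is integer-valued, so it vanishes outside $\mathcal B\cup(\mathcal B+Qt)$.

Expanding $\mathcal F$, we see that the left side of (12) is at most
$$\sum_{a,b}|h(a)||h(b)|\beta_t(a-b)\le\sum_a|h(a)|\big(\psi(a)+\psi(a-Qt)\big).$$
We have $|h|\le L^2$ and $\sum_a|\psi(a)-\psi(a-Qt)|\le4nQ/N$. So the last sum is at most $L^2(4n/R^7+8n/\sqrt N)\le n/R^5$. ∎

## 7. Proof of Theorem 1

From now on $\ell=L^{1/5}$. We need a localized form of Littlewood's $L^1$ inequality. It follows from the construction of McGehee, Pigno and Smith [MPS].

**Lemma 7.** We have $\displaystyle\int_{|G|>ne^{-\ell}}|G|\gg\ell$.

*Proof.* Put $N_0=\lceil ne^{-\ell/2}\rceil$. Split an initial segment of $A$ into consecutive blocks $\Lambda_1<\dots<\Lambda_r$ with $|\Lambda_i|=100^iN_0$. Since $|A|\ge n/L^2$, we can take $r\gg\ell$.

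Let $\varphi_i=\hat1_{\Lambda_i}/|\Lambda_i|$. Using the conjugate function, choose $h_i$ with only nonpositive frequencies such that $\operatorname{Re}h_i=|\varphi_i|$ and $\|h_i\|_2\le\sqrt2\,|\Lambda_i|^{-1/2}$. Put
$$\Xi=\frac12\sum_{i=1}^r\varphi_i\exp\Big(-\sum_{j>i}h_j\Big).$$
Since $e^{-s}+s/2\le1$ on $[0,1]$, induction on $r$ gives $|\Xi|\le1$. Also $\|\Xi\|_2\le N_0^{-1/2}$.

The function $\varphi_i\big(\exp(-\sum_{j>i}h_j)-1\big)$ has no frequency above $\max\Lambda_i$. Its Fourier coefficients have size at most $\|\varphi_i\|_2\sum_{j>i}\|h_j\|_2\le1/(6|\Lambda_i|)$. So the coefficients of $\Xi$ have real part at least $1/(4|\Lambda_k|)$ on $\Lambda_k$, and they vanish on the rest of $A$. As $w\ge1$ on $A$, we get $\operatorname{Re}\int G\,\Xi\ge r/4$.

By Cauchy–Schwarz, the set $\{|G|\le ne^{-\ell}\}$ contributes at most $(Bne^{-\ell}/N_0)^{1/2}=o(1)$ to this integral. ∎

Put $X=e^{3\ell}$, $Y=X^{10/\kappa}$ and $\delta=Y^{-5}$. Take $\mathcal T$ from Proposition 6, and define
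$$E'=\{x\in\mathfrak M(\delta):|G(x)|>ne^{-\ell}\},\qquad E=\{y\in\mathfrak M(Y^{-4}):|F(y)|>ne^{-2\ell}\}.$$
Then $|E'|\le Be^\ell/n$ and $|E|\le X/n$. Lemma 7 and Proposition 6 give $\int_{E'}|G|\gg\ell$, since the part outside $\mathfrak M(\delta)$ is at most $\delta e^\ell$.

*The mass of $F$ on $E$.* By (3) and (4),
$$\int_{E'}|G|\le o(1)+\sum_{k\le Y}\frac1k\int_{E'}|F(kx)|\,dx.$$
For $x\in E'$ and $k\le Y$, either $kx\in E$ or $|F(kx)|\le ne^{-2\ell}$. The second case contributes at most $LBe^{-\ell}=o(1)$ in total.

Suppose two solutions $x,x'$ of $kx=y$ satisfy $\|tx\|,\|tx'\|\le\delta$. Then $t(x-x')=0$, because $2\delta<1/k$. So the proportion of solutions lying in $\mathfrak M(\delta)$ is at most
$$\pi_k=\min\Big(1,\sum_{t\in\mathcal T}\frac{(k,t)}k\Big).$$
The first case therefore contributes at most $\sum_k(\pi_k/k)\int_E|F|$. Splitting the sum at $Y_0$ and using (2),
$$\sum_k\frac{\pi_k}k\le1+\log Y_0+Y_0^{-\kappa}\zeta(2-\kappa)\sum_{t\in\mathcal T}\sum_{d\mid t}d^{\kappa-1}\ll(\log L)^2.$$
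Consequently
$$\int_E|F|\gg\frac\ell{(\log L)^2}.\tag{13}$$

*The second transport.* Apply Section 4 with $p_0=L^{20}$ and $E_q=E$ for every $q$.

If $\Theta_q(x)\Theta_{q'}(x)\ne0$, then $qx$ and $q'x$ both lie in $\mathfrak M(Y^{-4})$. By (7), $q\mid q'$ and $q'\mid q$. Hence $|\Theta|\le1$. Moreover $\Theta$ vanishes outside a set of measure $X|E|\le e^{6\ell}/n$, so
$$\int F\Theta\le S(6\ell)+1.$$

If $\Theta_q(x)\ne0$, $l\le Y$ and $q\nmid l$, then (7) gives $lx\notin\mathfrak M(\delta)$. By Proposition 6 and Cauchy–Schwarz,
$$|\mathcal E(w)|\le XL\,(\delta n|E|)^{1/2}=o(1).$$

Combining (6), (8) and (13), we obtain
$$S(6\ell)+3\gg\frac\ell{\log L}\cdot\frac\ell{(\log L)^2}=L^{2/5-o(1)}.$$
But Proposition 5 gives $S(6\ell)\le L^{2/5-\eta+o(1)}$. This is a contradiction for large $n$. So (1) is impossible, and Theorem 1 follows by Lemma 2. ∎
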